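# Dispersive decay, modified scattering and Painlevé fronts in the β-Fermi–Pasta–Ulam–Tsingou chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of small localized solutions of the infinite Fermi–Pasta–Ulam–Tsingou (FPUT) chain whose potential has no cubic term. This includes the β-chain. Solutions decay at the linear rate and scatter with an explicit logarithmic phase correction. At the two sound fronts they converge to explicit Painlevé II profiles. Decay at the linear rate was previously known for nonlinear forces of degree greater than four. We reach the critical degree three.

## 1. Introduction

The FPUT chain is
$$\frac{dr_n}{d\tau}=p_{n+1}-p_n,\qquad \frac{dp_n}{d\tau}=V'(r_n)-V'(r_{n-1}),\qquad n\in\mathbb Z,$$
where $V(0)=V'(0)=0$ and $V''(0)=1$. It conserves $H=\sum(\frac12p_n^2+V(r_n))$. Write $N(r)=V'(r)-r$. The β-chain is the case $N(r)=\beta r^3$.

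### Previous results

Mielke and Patz [MP] proved that small $\ell^1$ data decay as in the linear chain when $N(r)=O(|r|^d)$ with $d>4$. To my knowledge this is the best previous result on dispersive decay for non-integrable FPUT chains. It leaves open the range $3\le d\le4$, and in particular the β-chain.

The KdV and modified KdV (mKdV) approximation theorems, including [NW, HJ, KL], concern long-wave limits. They do not describe a fixed solution as time tends to infinity.

Long-time asymptotics are known for the integrable Toda lattice [KT] and for mKdV [DZ, HN, GPR, HG]. Stewart [S] obtained them for the integrable Ablowitz–Ladik lattice by the space-time resonance method.

### Results

We assume the following.

**(V)** $V\in W^{5,q}$ near $0$ for some $q\in(1,6/5]$, and $V'''(0)=0$.

Put $\beta=V''''(0)/6$ and $\nu=\frac12(1-1/q)\in(0,\frac1{12}]$. Every $C^5$ potential with $V'''(0)=0$ satisfies (V), with $\nu=1/12$. The forces $N=\pm|r|^{d-1}r$ and $N=\pm|r|^d$ are also allowed, for every real $d>3$.

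Set $t=2\tau$, $u_{2n}=r_n$ and $u_{2n-1}=-p_n$. Define
$$(Df)_j=\tfrac12(f_{j+1}-f_{j-1}),\qquad (Cf)_j=\tfrac12(f_{j+1}+f_{j-1}),$$
and let $\sigma_j=(-1)^j$, $\chi=(1+\sigma)/2$, $\theta=(1-\sigma)/2$. The chain becomes
$$\dot u+D\big(u+\chi N(u)\big)=0.\tag{1.1}$$
It conserves $m_+=\sum u_j=\sum(r_n-p_n)$ and $m_-=\sum\sigma_ju_j=\sum(r_n+p_n)$.

Throughout, $v=j/t$. For $|v|<1$ we put
$$k=\arccos v,\qquad s=\sin k,\qquad \phi=t(vk-s).$$

**Theorem.** Assume (V), and let $\varepsilon=\|\langle j\rangle u(0)\|_{\ell^2}$ be sufficiently small. Then the solution of (1.1) is global, and the following hold for $t\ge1$.

**(a) Decay.** With $y=(|j|-t)/t^{1/3}$,
$$|u_j(t)|\lesssim\varepsilon t^{-1/3}\langle y\rangle^{-1/4}\quad(y\le0),\qquad |u_j(t)|\lesssim\varepsilon t^{-1/3}\langle y\rangle^{-3/4}\quad(y\ge0).$$

**(b) Modified scattering.** There is a continuous $A:(-1,1)\to\mathbb C$ with $|A|\lesssim\varepsilon$ such that, uniformly for $|j|<t$,
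$$u_j(t)=\frac1{\sqrt{ts}}\Big\{\operatorname{Re}\Big[A(v)\,e^{i\phi-\frac{3i\beta}8|A(v)|^2\log(ts^3)}\Big]+O\big(\varepsilon(ts^3)^{-\nu}\big)\Big\}.$$

**(c) All the energy is radiated.** We have
$$H=\frac14\int_{-1}^1\frac{|A(v)|^2}{\sqrt{1-v^2}}\,dv.$$
A nonzero solution is asymptotic in $\ell^2$ to a solution of the linear chain if and only if $\beta=0$.

**(d) Fronts.** Let $c_\beta=\sqrt{3|\beta|/2}$. Let $P_m$ solve $P''=xP-3\beta P^3$ with $P\sim\kappa\operatorname{Ai}$ at $+\infty$, where
$$\kappa=\frac{\tan(c_\beta m)}{c_\beta}\ \ (\beta>0),\qquad \kappa=m\ \ (\beta=0),\qquad \kappa=\frac{\tanh(c_\beta m)}{c_\beta}\ \ (\beta<0).$$
For every $R$, as $\tau\to\infty$,
$$\sup_{|j-2\tau|\le R\tau^{1/3}}\Big|\tau^{1/3}u_j(2\tau)-P_{m_+}\Big(\frac{j-2\tau}{\tau^{1/3}}\Big)\Big|\to0 .$$
The same holds for $(-1)^ju_{-j}$, with $m_-$ in place of $m_+$.

By (d), the rate $t^{-1/3}$ is attained whenever $(m_+,m_-)\ne(0,0)$. Our data are more localized than the $\ell^1$ data of [MP]. The condition $V'''(0)=0$ cannot be removed.

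**Corollary.** Let $V$ be smooth. All solutions with $\|\langle j\rangle u(0)\|_{\ell^2}$ sufficiently small tend to zero in $\ell^\infty$ if and only if $V'''(0)=0$.

*Proof.* Sufficiency is (a). If $V'''(0)\neq0$, then for every small $\gamma>0$ there is a nonzero solitary wave whose profile is $O(\gamma^2e^{-\gamma|x|})$. This is due to Friesecke and Pego [FP]; see properties (P1) and (P4) in [M]. The wave does not decay, and its initial weighted norm is $O(\gamma^{1/2})$. ∎

### Method

We start from the idea that Huh and Lee [HL] use for a Dirac equation, within the space-time resonance method of [GMS]. They propagate only one moment of the profile. Differentiating the profile in frequency produces a growing factor $t\nabla\Phi$, where $\Phi$ is the interaction phase. They split this factor into pieces. Some are divisible by derivatives of $\Phi$ in the input frequencies, and cost only that one moment. The others are divisible by $\Phi$, and are removed by a normal form.

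We perform both divisions in physical space, in Lemmas 2 and 3. This handles the degenerate dispersion at the fronts, the Umklapp interactions (the factor $\sigma$), and non-polynomial forces.

Normal forms with coefficients depending on $x/t$ appear in Delort [D]. Section 5 uses the wave packet testing of Ifrim and Tataru [IT], as adapted to mKdV in [HG]. Section 7 uses the mKdV scaling identity of [HN].

## 2. Preliminaries

We write $\|\cdot\|$ for the $\ell^2$ norm and $f_j^*=\max_{|i-j|\le1}|f_i|$. Implied constants depend only on $V$ and $q$ unless indicated otherwise. By (V), for small $r$,
$$|N^{(i)}(r)|\lesssim|r|^{3-i}\quad(0\le i\le3),\qquad N(r)=\beta r^3+O(|r|^{3+2\nu}).\tag{2.1}$$

Conservation of $H$ gives a global solution with $\|u\|\lesssim\varepsilon$. By Gronwall's inequality, $\langle j\rangle u$ is $C^1$ in time with values in $\ell^2$, and $\|\langle j\rangle u\|\lesssim\varepsilon$ for $0\le t\le100$. From now on $t\ge100$.

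Put
$$z=Du,\qquad b=Cu,\qquad W=ju-tCu,\qquad w=W/t,\qquad \rho=\big(|1-|v||+t^{-2/3}\big)^{1/2}.$$
Then $u_{j\pm1}=b_j\pm z_j$ and $\rho_{j\pm1}\sim\rho_j$.

The reflection $(\mathcal Sf)_j=\sigma_jf_{-j}$ commutes with $D$ and maps solutions to solutions. It exchanges $m_+$ and $m_-$, and $W[\mathcal Su]=-\mathcal SW[u]$.

Define the profile $\hat f(\omega)=e^{it\sin\omega}\sum_ju_je^{-ij\omega}$. Then $\hat f(0)=m_+$ and $\|\hat f'\|_{L^2(\mathbb T)}\sim\|W\|$. Hence
$$|\hat f(\omega)-m_+|\lesssim|\omega|^{1/2}\|W\|\qquad(\omega\in\mathbb R).\tag{2.2}$$

**Lemma 1.** Let $\mathfrak m=|m_+|+|m_-|+t^{-1/6}\|W\|$. If $|j|\ge t-Rt^{1/3}$, then
$$|u_j|+|z_j|/\rho\lesssim_R\mathfrak m\,t^{-5/6}\rho^{-3/2}.$$

*Proof.* By reflection we may take $j\ge0$. For $l=0,1$,
$$(D^lu)_j=\frac1{2\pi}\int_{-\pi}^{\pi}e^{i(j\omega-t\sin\omega)}(i\sin\omega)^l\hat f(\omega)\,d\omega .$$
Let $d=\rho+|\omega|$. By (2.2), $|\hat f|\lesssim\mathfrak m\,t^{1/6}d^{1/2}$. The second derivative of the phase is $O(td)$.

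If $j-t\ge t^{1/3}$, the first derivative satisfies $j-t\cos\omega\gtrsim td^2$ everywhere. Otherwise $\rho\sim_Rt^{-1/3}$, and the same bound holds outside an interval $|\omega|\lesssim_Rt^{-1/3}$. In that case we remove the interval with a smooth cutoff. It contributes $O_R(\mathfrak m\,t^{-(1+l)/3})$, which is acceptable.

One integration by parts bounds the remaining integral by
$$\frac1t\int d^{\,l-2}\big(|\hat f'|+|\hat f|/d\big)\lesssim\mathfrak m\,t^{-5/6}\Big[\Big(\int d^{\,2l-4}\Big)^{1/2}+\int d^{\,l-5/2}\Big]\lesssim\mathfrak m\,t^{-5/6}\rho^{\,l-3/2}.\qquad∎$$

### The bootstrap hypothesis

Let $\delta=K\varepsilon$, where $K\ge1$ will be chosen large. We then take $\varepsilon$ so small that $\delta\ll1$ and $\delta^2\le\varepsilon$. Assume that on $[100,T]$
$$\|W\|\le\delta t^{1/6},\qquad |u|+|z|/\rho\le\mu:=\delta(t\rho)^{-1/2}.\tag{B}$$
The corresponding norms are continuous in time, and (B) holds strictly at $t=100$ if $K$ is large. It therefore suffices to improve $\delta$ to $\delta/2$. Until that is done, implied constants are independent of $K$ and $T$.

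We have $\rho\mu^2=\delta^2/t$ and $\|\mu^3\|\lesssim\delta^3t^{-5/6}$. Errors will be measured by
$$\mathcal E=\rho\mu^2w^*+\mu^3/t.$$
It satisfies
$$\rho\mu^5\le\mathcal E,\qquad\|t\mathcal E\|\lesssim\delta^3t^{-5/6}.\tag{2.3}$$

In the *interior* $t-|j|\ge2t^{1/3}$ we have $s\sim\rho\lesssim1$. The next lemma says that there the solution is locally a plane wave of wave number $k$. For $|j|<t$, define
$$\xi=u-iz/s.$$

**Lemma 2.** In the interior, $|\xi|\lesssim\mu$ and
$$Cz=vz+O(w^*+\mu/t),\qquad Dz=-s^2u+O(w^*+\mu/t).\tag{2.4}$$
Moreover, with $\Delta=w^*/\rho+\mu/(t\rho^2)$,
$$\xi_{j\pm1}=e^{\pm ik_j}\xi_j+O(\Delta),\qquad\dot\xi=-is\xi+O(\Delta).\tag{2.5}$$

*Proof.* From $b=vu-w$ and $D^2=C^2-1$ we get
$$Cz=vz+b/t-Dw,\qquad Dz=-s^2u+z/t-vw-Cw.$$
This proves (2.4). It follows that
$$u_{j\pm1}=vu\pm z-w,\qquad z_{j\pm1}=vz\mp s^2u+O(w^*+\mu/t).$$
The main terms combine to give
$$(vu\pm z)-\frac is(vz\mp s^2u)=(v\pm is)\xi.$$

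Next, $D(\chi N(u))=O(\rho\mu^3)=O(\mu/t)$. Hence $\dot u=-z+O(\mu/t)$ and $\dot z=s^2u+O(w^*+\mu/t)$.

Finally, the time derivative and the one-step differences of $1/s$ are $O(t^{-1}\rho^{-3})$, and they multiply $z=O(\rho\mu)$. This proves (2.5). ∎

## 3. The normal form

Fix $0<k\le2\pi/3$, with $v=\cos k$ and $s=\sin k$. On functions of $\xi=Re^{i\alpha}$, define
$$\mathsf T=-s\,\partial_\alpha,\qquad \mathsf Df=\tfrac12\big[f(e^{ik}\xi)-f(e^{-ik}\xi)\big],\qquad \mathsf Cf=\tfrac12\big[f(e^{ik}\xi)+f(e^{-ik}\xi)\big].$$
By (2.5), these model $\partial_t$, $D$ and $C$. Put
$$\mathsf N(\xi)=N(\operatorname{Re}\xi),\qquad E=-\mathsf T\mathsf C\mathsf N-v\,\mathsf D\mathsf N.$$

**Lemma 3.** For small $|\xi|$ there are real $C^1$ functions $B^\pm(k,\xi)$ such that
$$(\mathsf T+\mathsf D)B^+=E-2(\mathsf T+\mathsf D)\mathsf N,\qquad(\mathsf T-\mathsf D)B^-=E,\tag{3.1}$$
$$|B^\pm|+k|\partial_kB^\pm|\lesssim k^2|\xi|^3,\qquad|\nabla_\xi B^\pm|\lesssim k^2|\xi|^2.\tag{3.2}$$

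*Proof.* Expand $N(R\cos\alpha)=\sum_hN_h(R)e^{ih\alpha}$. The substitution $r=R\cos\alpha$ gives
$$\|N''''(R\cos\alpha)\sin\alpha\|_{L^q_\alpha}\lesssim R^{-1/q}.$$
Together with (2.1), this yields
$$\|\partial_\alpha^4\mathsf N\|_{L^q_\alpha}+R\|\partial_\alpha^3\partial_R\mathsf N\|_{L^q_\alpha}\lesssim R^3.$$
By the Hausdorff–Young and Hölder inequalities, for $n\ge1$,
$$\sum_{|h|\ge n}\big(|h|^3|N_h|+Rh^2|N_h'|\big)\lesssim n^{-2\nu}R^3.\tag{3.3}$$

The $h$-th Fourier coefficient of $E$ is $i(hs\cos hk-v\sin hk)N_h$. It vanishes for $|h|\le1$. The operator $\mathsf T\pm\mathsf D$ has symbol $-i(hs\mp\sin hk)$. In particular, $\mathsf T+\mathsf D$ annihilates the modes $|h|\le1$.

For $|h|\ge2$, put $x=|h|k$ and $S(x)=\sin x/x$, and define
$$Q_h^\pm(k)=\frac{v\sin hk-hs\cos hk}{hs\mp\sin hk}=\frac{S(x)\cos k-S(k)\cos x}{S(k)\mp S(x)}.$$
Then (3.1) is solved by
$$B^+=\sum_{|h|\ge2}(Q_h^+-2)N_he^{ih\alpha},\qquad B^-=\sum_{|h|\ge2}Q_h^-N_he^{ih\alpha}.$$
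By (3.3), both (3.2) and the $C^1$ regularity follow once we show
$$|Q_h^+-2|+|Q_h^-|+k\,|(Q_h^\pm)'(k)|\lesssim x^2.\tag{3.4}$$

*Small $x$.* The numerator of $Q^\pm_h$ and the function $S(k)-S(x)$ are entire in $(k^2,x^2)$, and both vanish when $k^2=x^2$. After division by $x^2-k^2$, their values at the origin are $1/3$ and $1/6$. Also $S(k)+S(x)$ equals $2$ at the origin.

So $Q^+_h$ and $Q^-_h$ are fixed analytic functions of $(k^2,x^2)$ near the origin, with values $2$ and $0$ there. Since $k\le x$ and $k\,d/dk=k\partial_k+x\partial_x$, (3.4) holds for $x\le x_0$, for some absolute $x_0>0$.

*The range $x\ge x_0$.* The function $S$ decreases strictly on $[0,\pi]$. For $x\ge\pi$ we have $|S(x)|\le1/\pi<S(2\pi/3)$. Since $x\ge2k$, compactness gives $S(k)-|S(x)|\gtrsim1$. The left side of (3.4) is therefore $O(1+x)=O(x^2)$. ∎

## 4. The weighted estimate

**Proposition 4.** Under (B), $\|W(t)\|\lesssim\varepsilon t^{1/6}$.

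*Proof.* We construct a cubic correction of $W$ that satisfies a good energy estimate.

**Step 1: an exact identity.** Define
$$M(b,z)=\tfrac12[N(b+z)+N(b-z)],\qquad G(b,z)=\tfrac12\int_{-1}^1N'(b+\gamma z)\,d\gamma.$$
Then $CN(u)=M$ and $DN(u)=zG$. Put $g=\theta G=O(\mu^2)$ and
$$\mathcal L=\partial_t+(1+g)D.$$
Equation (1.1) says $\mathcal Lu=0$. Consequently
$$\mathcal L(ju)=(1+g)b,\qquad\mathcal LN(u)=(1+g)z\,(G-N'(u)).$$

Applying $C$ to (1.1) gives $D(b+\theta M)=-\dot b$. Hence $\mathcal L(b+\theta M)=\theta(\dot M-G\dot b)$. On even sites $\dot u=-z$, so on odd sites $\dot b=-Cz$ and $\dot z=-Dz$. Since $W-t\theta M=ju-t(b+\theta M)$, we obtain
$$\mathcal L(W-t\theta M)=\theta\big[Gb-M+t\big((M_b-G)Cz+M_zDz\big)\big].$$

Set $X=W-t\theta M-tN(u)$. By (2.3),
$$\mathcal LX=tF+O(t\mathcal E),\qquad F=\theta\big[(M_b-G)Cz+M_zDz\big]-z\,(G-N'(u)).\tag{4.1}$$
Taylor's formula and (2.1) give
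$$|M_b-G|\lesssim z^2,\qquad|M_z|\lesssim u^*|z|,\qquad|G-N'(u)|\lesssim z^2+u^*|b-u|.\tag{4.2}$$

**Step 2: the region $j\ge t-4t^{1/3}$.** Lemma 1 gives
$$u^*+z^*/\rho\lesssim\tilde\mu:=\mu/(t^{1/3}\rho)\le\mu.$$
Both $b-u=(v-1)u-w$ and $Dz=(C+1)(b-u)$ are $O(\rho^2\tilde\mu+w^*)$. By (4.2),
$$|F|\lesssim\rho^3\tilde\mu^3+\rho\tilde\mu^2w^*\le\mathcal E.\tag{4.3}$$

**Step 3: the region $-t/3\le j\le t-2t^{1/3}$.** Here and at the neighbouring sites, $k\le2\pi/3$ and $k\sim s\sim\rho$.

In $F$, replace $Cz$ by $vz$ and $Dz$ by $-s^2u$. By (2.4) and (4.2), the error is $O(\mathcal E)$.

Then replace the argument $b$ of $M_b$, $M_z$ and $G$ by $vu=b+w$. These three functions have $b$-derivatives of size $O(\mu)$, and each multiplies a factor of size $O(\rho\mu)$. The error is again $O(\mathcal E)$.

Since $\operatorname{Re}(e^{\pm ik}\xi)=vu\pm z$, we have $\mathsf C\mathsf N=M(vu,z)$ and $\mathsf D\mathsf N=zG(vu,z)$. Also $\mathsf Tu=-z$ and $\mathsf Tz=s^2u$. Thus, with arguments $(vu,z)$,
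$$E=(M_b-G)vz-s^2uM_z,\qquad(\mathsf T+\mathsf D)\mathsf N=z(G-N'(u)).$$
We conclude that
$$F=\theta E-(\mathsf T+\mathsf D)\mathsf N+O(\mathcal E).\tag{4.4}$$

Now evaluate $B^\pm$ at $(k_j,\xi_j)$. Both $\dot k$ and $k_{j\pm1}-k_j$ are $O(1/(t\rho))$, and $\rho^2\mu^2\Delta=\mathcal E$. So (2.5) and (3.2) give
$$\partial_tB^\pm=\mathsf TB^\pm+O(\mathcal E),\qquad DB^\pm=\mathsf DB^\pm+O(\mathcal E),\qquad gDB^\pm=O(\rho^2\mu^5)=O(\mathcal E).$$
Let $B=\frac12(B^+-\sigma B^-)$. Using $D(\sigma f)=-\sigma Df$, (3.1) and (4.4), we find
$$\mathcal LB=F+O(\mathcal E),\qquad|B|\lesssim\rho^2\mu^3.\tag{4.5}$$

**Step 4: gluing.** Let $\zeta=\zeta_0((t-j)/t^{1/3})$, where $\zeta_0$ is smooth, vanishes on $(-\infty,3]$ and equals $1$ on $[4,\infty)$. For $j\ge-t/2$, put
$$Y^+=X-t\zeta B.$$
The time derivative and the differences of $\zeta$ are $O(t^{-1/3})$. They are supported where $\rho\sim t^{-1/3}$, and there $t^{-1/3}\rho^2\mu^3\sim\mu^3/t$. Therefore (4.1), (4.3) and (4.5) give, for $j\ge-t/3$,
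$$\mathcal LY^+=t(1-\zeta)F+O(t\mathcal E)=O(t\mathcal E),\qquad Y^+-W=O(t\mu^3).$$

The sequence $Y^-=-\mathcal S\,Y^+[\mathcal Su]$ satisfies the same two bounds for $j\le t/3$. Take a smooth $\zeta_1(v)$ equal to $0$ for $v\le-1/4$ and to $1$ for $v\ge1/4$. Set $Y=\zeta_1Y^++(1-\zeta_1)Y^-$. The commutator with $\zeta_1$ contributes $O(t^{-1}(Y^+-Y^-)^*)=O(\mu^3)$. By (2.3),
$$\|\mathcal LY\|\lesssim\delta^3t^{-5/6},\qquad\|Y-W\|\lesssim\delta^3t^{1/6}.\tag{4.6}$$

**Step 5: energy.** We have $\sum Y\,DY=0$, $|\dot g|\lesssim\rho\mu^2=\delta^2/t$ and $\|Y\|\lesssim\delta t^{1/6}$. Hence
$$\frac d{dt}\sum\frac{Y^2}{1+g}=2\sum\frac{Y\,\mathcal LY}{1+g}-\sum\frac{\dot g\,Y^2}{(1+g)^2}=O(\delta^4t^{-2/3}).$$
Integrating from $t=100$ gives $\|Y\|^2\lesssim\varepsilon^2+\delta^4t^{1/3}$. The claim follows from (4.6) and $\delta^2\le\varepsilon$. ∎

## 5. Wave packets and the proof of (a), (b)

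Let $\lambda_0\ge10^4$ be a constant to be chosen. Until it is chosen, implied constants do not depend on it.

Fix $v_0=\cos k_0\in(-1,1)$ and $s_0=\sin k_0$. For $t_0:=\lambda_0s_0^{-3}\le t\le T$, put
$$\lambda=ts_0^3,\qquad L=(ts_0)^{1/2},\qquad y=\frac{x-v_0t}L,\qquad\eta=\varepsilon\lambda^{-\nu}+\delta\lambda^{-1/2}.$$
We will use the identities $Ls_0=\lambda^{1/2}$, $L^3=t\lambda^{1/2}$ and $L^{-1/2}t^{1/6}=\lambda^{-1/12}$.

Regard $v,k,s,\phi$ as functions of a real variable $x$ in place of $j$. On the window $|y|\le2$ we have $|v-v_0|\le2s_0^2\lambda^{-1/2}$. So the window lies in the interior, and on it
$$s=s_0(1+O(\lambda^{-1/2})),\qquad k=k_0+O(1/L),$$
$$\phi_t=-s,\qquad\phi_x=k,\qquad\phi_{xx}=-\frac1{ts},\qquad\phi_{xxx}=O(L^{-3}).$$

**The amplitude is almost constant on the window.** Let $a_j=(ts_j)^{1/2}e^{-i\phi_j}\xi_j$, which is $O(\delta)$. By (2.5),
$$|a_{j+1}-a_j|\lesssim L^{-1}\big(W_j^*+\delta\lambda^{-1/2}\big).$$
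Sum over the window, and use Cauchy–Schwarz and Proposition 4. This shows that $a_j$ varies by $O(\eta)$. If $a_\circ$ is any one of its values, then on the window
$$u_j=L^{-1}\big[\operatorname{Re}(a_\circ e^{i\phi_j})+O(\eta)\big].\tag{5.1}$$

For $f\in C_c^\infty(-1,1)$, consider $\Sigma=L^{-1}\sum f(y_j)e^{-2i\phi_j}$. Shifting the index gives $\Sigma=e^{-2ik_0}\Sigma+O(1/L)$. Since $|1-e^{-2ik_0}|=2s_0$, we get $\Sigma=O(\lambda^{-1/2})$. Therefore
$$\sum_ju_jf(y_j)e^{-i\phi_j}=\tfrac12a_\circ\int f+O_f(\eta).\tag{5.2}$$

Fix a real $\psi\in C_c^\infty(-1,1)$ with $\int\psi=2$, and define
$$\Psi=\psi(y)e^{-i\phi},\qquad\Gamma(t,v_0)=\sum_ju_j\Psi_j.$$
By (5.2), $\Gamma=a_\circ+O(\eta)$. By (1.1),
$$\dot\Gamma=\sum u\,(\partial_t+D)\Psi+\sum\chi N(u)\,D\Psi.\tag{5.3}$$

**The linear term.** Taylor expansion gives
$$e^{i\phi}D\Psi=\Big(1+\frac i{2ts}\Big)\Big(-is\psi+\frac vL\psi'-\frac{is}{2L^2}\psi''\Big)+O(L^{-3}),$$
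$$e^{i\phi}\partial_t\Psi=is\psi-\Big(\frac{v_0}L+\frac y{2t}\Big)\psi'.$$
Since $(v-v_0)/L=y/t$ and $s/L^2=1/t+O(L^{-3})$, it follows that
$$(\partial_t+D)\Psi=\frac1{2t}e^{-i\phi}(y\psi-i\psi')'+O(L^{-3}).$$
All terms are supported in the window, and $(y\psi-i\psi')'$ has integral zero. By (5.2), the first sum in (5.3) is $O(\eta/t)$.

**The nonlinear term.** We use $D\Psi=-is_0\Psi+O(1/L)$, (5.1) and (2.1). The remainder in (2.1) contributes $O(\delta^3L^{-2\nu}/t)=O(\eta/t)$. With
$$I_n=L^{-1}\sum_j\chi_j\psi(y_j)e^{in\phi_j}=O(1),$$
we obtain
$$\dot\Gamma=-\frac{i\beta}{8t}\Big(3|\Gamma|^2\Gamma I_0+\Gamma^3I_2+3|\Gamma|^2\bar\Gamma I_{-2}+\bar\Gamma^3I_{-4}\Big)+O(\eta/t).$$

A Riemann sum gives $I_0=1+O(1/L)$. Differentiating term by term gives $\dot I_n=-ins_0I_n+O(1/L)$. So for $n=2,-2,-4$,
$$\frac{I_n}t=\frac d{dt}\Big(\frac{iI_n}{nL^2}\Big)+O\big(t^{-1}\lambda^{-1/2}\big).$$
Define
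$$\tilde\Gamma=\Gamma-\frac{\beta}{8L^2}\Big(\tfrac12\Gamma^3I_2-\tfrac32|\Gamma|^2\bar\Gamma I_{-2}-\tfrac14\bar\Gamma^3I_{-4}\Big)=\Gamma+O(\eta).$$
Since $\dot\Gamma=O(\delta/t)$, we get
$$\frac{d\tilde\Gamma}{dt}=-\frac{3i\beta}{8t}|\tilde\Gamma|^2\tilde\Gamma+O(\eta/t).\tag{5.4}$$

**Closing the bootstrap.** By (5.4), $|\tilde\Gamma(t)|\le|\tilde\Gamma(t_0)|+O(\eta(t_0))$. At time $t_0$, the window is within distance $O(\lambda_0^{2/3}t_0^{1/3})$ of a front. So Lemma 1 and Proposition 4 give $|a_\circ(t_0)|\le c(\lambda_0)\varepsilon$.

Given $(t,j)$ with $|j|<t$ and $ts^3\ge\lambda_0$, take $v_0=j/t$. We obtain
$$(t\rho)^{1/2}\big(|u_j|+|z_j|/\rho\big)\le c'(\lambda_0)\,\varepsilon+O(\lambda_0^{-1/2}\delta).$$
At all other points $|j|\ge t-\lambda_0^{2/3}t^{1/3}$, and the same bound follows directly from Lemma 1 and Proposition 4.

Choose first $\lambda_0$ large, then $K$ large, then $\varepsilon$ small. Together with Proposition 4, this improves $\delta$ to $\delta/2$ in (B). Hence (B) holds for all $t\ge100$, with $\delta\sim\varepsilon$. Part (a) follows from (B) and Lemma 1. For $1\le t\le100$ it follows from $\|\langle j\rangle u\|\lesssim\varepsilon$.

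**Asymptotics.** Now $\eta\lesssim\varepsilon\lambda^{-\nu}$. By (5.4), $|\tilde\Gamma|^2$ converges with error $O(\varepsilon^2\lambda^{-\nu})$. Insert its limit into (5.4) and integrate. This gives $A(v_0)=O(\varepsilon)$ with
$$\Gamma(t,v_0)=A(v_0)e^{-\frac{3i\beta}8|A(v_0)|^2\log\lambda}+O(\varepsilon\lambda^{-\nu}).\tag{5.5}$$
The function $A$ is continuous, because it is the locally uniform limit of $\Gamma e^{\frac{3i\beta}8|\Gamma|^2\log\lambda}$.

Taking $v_0=j/t$ and $a_\circ=a_j$ proves (b) when $ts^3\ge\lambda_0$. When $ts^3<\lambda_0$, (b) follows from (a). ∎

## 6. Proof of (c)

Let $f\in C_c^\infty(-1,1)$, and write $u^2=\frac12|\xi|^2+\frac12\operatorname{Re}\xi^2$. For large $t$, on the support of $f(v)$, (2.5) gives
$$\xi_j^2=\frac{\xi_{j+1}^2-\xi_j^2}{e^{2ik_j}-1}+O_f(\mu\Delta).$$
Summation by parts shows that $\sum f(v_j)\xi_j^2=O_f(t^{-1}+\|w\|)$, which tends to zero. By (5.5), $|\xi_j|^2=(|A(v_j)|^2+o(1))/(ts_j)$. Hence
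$$\sum f(v_j)u_j^2\to\frac12\int\frac{f|A|^2}{s}\,dv.$$
By (a), $\sum_{|v|\ge1-\gamma}u_j^2\lesssim\varepsilon^2(\gamma^{1/2}+t^{-1/3})$ and $H=\frac12\|u\|^2+o(1)$. Letting $f$ increase to $1$ gives the energy identity.

If $\beta=0$, then $|N'(r)|\lesssim|r|^{2+2\nu}$. So
$$\|D(\chi N(u))\|\lesssim\|u^*z\|_\infty\|u\|_\infty^{2\nu}\|u\|\lesssim t^{-1-2\nu/3}.$$
This is integrable, and $e^{tD}u(t)$ converges in $\ell^2$.

Conversely, suppose $\beta\ne0$ and $u(t)-e^{-tD}u_+\to0$ in $\ell^2$. Let $J\subset(-1,1)$ be a compact interval. By Cauchy–Schwarz, the linear maps $\Gamma_t:f\mapsto\sum f_j\Psi_j$ are bounded from $\ell^2$ to $L^2(J,dv_0)$, uniformly for large $t$.

For finitely supported $f$, $\Gamma_te^{-tD}f$ converges, by (5.5) for the linear chain. By density it converges for every $f\in\ell^2$. Thus $\Gamma_tu(t)$ converges in $L^2(J)$.

Comparing (5.5) at times $t$ and $\gamma t$ gives
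$$A\,\big(e^{-\frac{3i\beta}8|A|^2\log\gamma}-1\big)=0\quad\text{for all }\gamma>0.$$
So $A=0$. Then $H=0$, and $u=0$. ∎

## 7. Proof of (d)

We use the following result [BBDI, §§2–3, Theorems 2.1 and 3.1]. A real global solution of $P''=xP\pm2P^3$ that tends to zero at both ends is an Ablowitz–Segur solution. It is determined by a number $\kappa$ with $P\sim\kappa\operatorname{Ai}$ at $+\infty$. Its improper integral over $\mathbb R$ is $\operatorname{artanh}\kappa$ for the sign $+$, and $\arctan\kappa$ for the sign $-$.

By reflection it suffices to treat the right front.

**Compactness.** For $h\to0$, let $U_h(t,x)$ be piecewise linear in $x$, with
$$U_h(t,x_j)=h^{-1}u_j(h^{-3}t),\qquad x_j=h(j-h^{-3}t).$$
We have $u_{j+1}-u_j=z+(v-1)u-w$. On compact subsets of $(0,\infty)\times\mathbb R$, the last two terms are $O(h^{5/2})$. So by (B), $U_h$ and $\partial_xU_h$ are locally uniformly bounded.

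For $\varphi\in C_c^\infty(\mathbb R)$, (1.1) and Taylor's formula give
$$\frac d{dt}\,h\sum_jU_h(t,x_j)\varphi(x_j)=h\sum_j\Big(\tfrac16U_h\varphi'''+\beta\chi_jU_h^3\varphi'\Big)(t,x_j)+o(1).$$
Thus, locally in $t$, $\int U_h\varphi$ is within $o(1)$ of a uniformly Lipschitz function. Together with the Lipschitz bound in $x$, this shows that every sequence $h\to0$ has a subsequence along which $U_h$ converges locally uniformly.

Since $\chi$ has mean $1/2$, any limit $U$ satisfies, in distributions,
$$U_t+\tfrac16U_{xxx}+\tfrac\beta2(U^3)_x=0.$$
In the new variables, $W_j=x_jU_h-\frac t2\Delta_hU_h$, where $\Delta_h$ is the second difference quotient. So (B) gives
$$|U|\lesssim\varepsilon t^{-1/3}\langle x/t^{1/3}\rangle^{-1/4},\qquad|UU_x|\lesssim\frac{\varepsilon^2}t,\qquad\big\|xU-\tfrac t2U_{xx}\big\|_{L^2}\lesssim\varepsilon t^{1/6}.\tag{7.1}$$

**The limit solves Painlevé II.** Put
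$$\Lambda=xU-\tfrac t2U_{xx}-\tfrac{3\beta}2tU^3.$$
By (7.1), $\|\Lambda(t)\|_{L^2}\lesssim\varepsilon t^{1/6}$ for all $t>0$. Direct computation gives $\Lambda_x=U+xU_x+3tU_t$ and
$$\Lambda_t+\tfrac16\Lambda_{xxx}+\tfrac{3\beta}2U^2\Lambda_x=0.$$
The computation uses $\partial_t(U^3)=3U^2U_t$. This is justified by mollifying in $x$, since locally $U\in L^\infty_tH^2_x$ and $U_t\in L^\infty_tH^{-1}_x$.

The coefficient $U^2$ is bounded, with Lipschitz constant $O(\varepsilon^2/t)$ in $x$. Mollification, Friedrichs' commutator lemma and Gronwall's inequality give, for $0<t_1<t$,
$$\|\Lambda(t)\|_{L^2}\le(t/t_1)^{O(\varepsilon^2)}\|\Lambda(t_1)\|_{L^2}\lesssim\varepsilon\,(t/t_1)^{O(\varepsilon^2)}t_1^{1/6}.$$
Letting $t_1\to0$ gives $\Lambda=0$. Hence $P=U(2,\cdot)$ solves $P''=xP-3\beta P^3$. By (7.1), it tends to zero at both ends.

**Identifying the profile.** Take $\varphi\in C_c^\infty$ with $\varphi(0)=1$. Write $\varphi(x)=\int\tilde\varphi(\gamma)e^{-ix\gamma}d\gamma$. At lattice time $t=2h^{-3}$, with $\omega=h\gamma/R$ and $R\ge1$,
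$$\sum_ju_j\,\varphi\Big(\frac{h(j-t)}R\Big)=\int\tilde\varphi(\gamma)\,e^{it(\omega-\sin\omega)}\hat f(\omega)\,d\gamma=m_++O(\varepsilon R^{-1/2}).$$
Here we used (2.2) and $t|\omega-\sin\omega|\le|\gamma|^3/R^3$.

Let $h\to0$ and then $R\to\infty$. The improper integral of $P$ exists, so smooth cutoffs recover its value. Therefore $\int P=m_+$.

If $\beta\ne0$, the quoted result applied to $c_\beta P$ gives $P=P_{m_+}$. If $\beta=0$, the same follows from $\int\operatorname{Ai}=1$.

The limit does not depend on the subsequence. So $U_h(2,\cdot)\to P_{m_+}$ locally uniformly. Taking $h=\tau^{-1/3}$ proves (d). ∎
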